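# Finiteness of arithmetic complex reflection groups in each dimension, and hyperbolic quotients of congruence lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for each $m$ there are only finitely many conjugacy classes of maximal arithmetic complex reflection groups in $PU(m,1)$. This follows from a theorem valid in every rank one symmetric space $X$. All but finitely many congruence lattices in $\operatorname{Isom}(X)$ have a quotient that kills every elliptic, parabolic and short loxodromic element, and is a torsion-free hyperbolic group of cohomological dimension $\dim X$. It also follows that there are only finitely many congruence link complements in $S^3$, and that the arithmetic lattices in $\operatorname{Isom}(X)$ with a bounded number of generators lie in finitely many commensurability classes.

## 1. Introduction

Basak [Ba] added a group in $PU(9,1)$ to the short list of known lattices generated by complex reflections. Earlier examples are due to Deligne–Mostow, Thurston and Allcock [Al], among others. We show that in each dimension the list of maximal arithmetic examples is finite.

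### Previous results

*Reflection groups.* In real hyperbolic space there are only finitely many maximal arithmetic reflection groups. This is due to Agol–Belolipetsky–Storm–Whyte [ABSW] and Nikulin [Ni], building on work of Vinberg, Nikulin, Long–Maclachlan–Reid and Agol. Fisher–Hurtado [FH] and Raimbault gave other proofs in each fixed dimension. These arguments use the Coxeter polytope, which has no analogue when the mirrors have real codimension two. Belolipetsky [Be1] raised the finiteness question for complex reflection groups in a given dimension. Stover [St] proved finiteness theorems for triangle groups in $PU(2,1)$.

*Torsion and parabolic generators.* There are only finitely many congruence Fuchsian groups of genus zero, as Rademacher conjectured for the modular group (Dennin, Thompson, and in general [LMR]). Baker and Reid [BR] posed the three-dimensional analogue: are there only finitely many congruence link complements in $S^3$? This is known for principal congruence groups [BGR]. The preprint [Be2] addresses arithmetic Kleinian groups generated by elements of finite order.

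*Few generators.* Biringer and Souto [BS] proved that closed arithmetic hyperbolic 3-manifolds with bounded rank and injectivity radius bounded below lie in finitely many commensurability classes. Zevenbergen's work [Ze] on arithmetic hyperbolic manifolds of bounded rank removes the hypothesis on the injectivity radius. See also [CLM] for surface bundles.

### Results

Let $X$ be a real, complex, quaternionic or octonionic hyperbolic space of real dimension $n\ge2$, with curvature in $[-4,-1]$. Let $G=\operatorname{Isom}(X)$. The translation length of $\gamma\in G$ is $\ell(\gamma)=\inf_x d(x,\gamma x)$. It is zero for elliptic and parabolic elements. Congruence lattices are defined in §2, and they include all maximal arithmetic lattices.

**Theorem A.** *Fix $X$, an integer $k\ge1$ and a real number $\ell_0\ge0$. With finitely many exceptions up to conjugacy, every congruence lattice $\Gamma<G$ has a quotient $\bar\Gamma$ such that:*

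1. *every $\gamma\in\Gamma$ with $\ell(\gamma)\le\ell_0$ maps to $1$;*
2. *$\bar\Gamma$ is a torsion-free word-hyperbolic group of cohomological dimension $n$;*
3. *every subgroup of $\bar\Gamma$ generated by $k$ elements is free.*

Call a lattice *$(k,\ell_0)$-generated* if it is generated by $k$ elements together with any number of elements of translation length at most $\ell_0$.

**Theorem B.** *Fix $X$, $k$ and $\ell_0$. Only finitely many conjugacy classes of congruence lattices in $G$ contain a $(k,\ell_0)$-generated lattice. In particular, up to conjugacy, the $(k,\ell_0)$-generated arithmetic lattices lie in finitely many commensurability classes.*

**Corollary C.** *For each $m$, there are only finitely many conjugacy classes of arithmetic lattices in $PU(m,1)$ that are generated by complex reflections and are maximal with this property. The same holds in every $G$, with complex reflections replaced by any conjugation-invariant set of elements of finite order.*

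In quaternionic and octonionic hyperbolic spaces of real dimension at least $8$, all lattices are arithmetic (Corlette, Gromov–Schoen). There the corollary needs no arithmeticity hypothesis.

**Corollary D.** *There are only finitely many congruence link complements in $S^3$. More generally, there are only finitely many in all closed 3-manifolds whose fundamental groups have $k$ generators. For each $X$, only finitely many congruence orbifolds $\Gamma\backslash X$ have simply connected underlying space.*

**Corollary E.** *For all but finitely many conjugacy classes of congruence lattices $\Gamma<PU(m,1)$, the fundamental group of every smooth projective model of $\Gamma\backslash\mathbb B^m$ surjects onto a hyperbolic group of cohomological dimension $2m$.*

Our constants depend on $X$ and are not explicit. We do not decide whether complex reflection lattices exist in arbitrarily large dimension.

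### Method

We enclose the thin part of $X$ in proper convex sets that are far apart, and then collapse these sets to points. The collapsing (§5) follows ideas from geometric small cancellation theory [DG, Co, FM].

The main new step is the construction of the convex sets (§4). Repeatedly merging nearby pieces of the thin part and taking convex hulls might fill all of $X$. Instead we add, in each dimension $j$, the totally geodesic subspaces spanned by subgroups with generators of size at most $t_j$, for a rapidly growing sequence $t_j$. Two nearby subspaces then lie in a third one of the family, so the union is already locally quasiconvex. The congruence hypothesis enters through strong approximation, which provides small generators along the entire thick part of each subspace (§3). The use of the arithmetic Margulis lemma for problems of this kind comes from [FH].

## 2. Preliminaries

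### Geometry

For $\gamma\in G$, the displacement function $d_\gamma(x)=d(x,\gamma x)$ is convex. The *$r$-thin part* for a discrete group $\Gamma$ is
$$T_r=T_r(\Gamma)=\{x\in X: d_\gamma(x)\le r\text{ for some }\gamma\in\Gamma\setminus\{1\}\}.$$
Triangles in $X$, including those with ideal vertices, are $1$-slim.

A metric space is *$\delta$-hyperbolic* if its Gromov products satisfy
$$(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta.$$
If this holds for one $w$ and all $x,y,z$, it holds for every $w$ with $2\delta$ in place of $\delta$.

A *subspace* of $X$ is a complete connected totally geodesic submanifold. Let $\Delta<G$ be discrete. If its limit set has at least two points, the *core* of $\Delta$ is the smallest subspace whose boundary contains the limit set. The core is $\Delta$-invariant and lies in every $\Delta$-invariant subspace. It contains the core of any subgroup that has one.

If $\Delta$ has no core, it fixes a point $z\in X\cup\partial X$. By convexity, each $d_\gamma$ with $\gamma\in\Delta$ is then non-increasing along geodesics towards $z$.

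The group $\Delta$ is *non-elementary* if it has a core of dimension at least $2$. It then contains a non-abelian free group and fixes no point of $\partial X$.

**Definition.** A subgroup of $G$ is *$t$-bounded at $x$* if it is generated by at most $t$ elements, each moving $x$ by at most $t$. It is *$t$-bounded* if this holds for some $x\in X$.

### Arithmetic lattices

We identify $G$ with $\operatorname{Aut}(\mathfrak g)\subset GL(\mathfrak g)$, where $\mathfrak g$ is its real Lie algebra.

A lattice $\Gamma<G$ is *arithmetic* if it is commensurable with $p(\mathbf G(\mathbb Z))$, where $\mathbf G$ is a simply connected almost $\mathbb Q$-simple group and $p:\mathbf G(\mathbb R)\to G^\circ$ is a surjective homomorphism with compact kernel. It is *congruence* if in addition
$$\Gamma\supset p(\mathbf G(\mathbb Q)\cap U)$$
for some compact open subgroup $U<\mathbf G(\mathbb A_f)$. For example, the projective automorphism groups of the Hermitian lattices in [Al, Ba] are congruence.

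We use three standard facts. See [Bo] for the first two and [Wa] for the third.

**(A1)** The map $dp$ embeds the rational Lie algebra $\mathfrak g_{\mathbb Q}$ of $\mathbf G$ in $\mathfrak g$. The image is $\Gamma$-invariant and spans $\mathfrak g$ over $\mathbb R$. The action of $\Gamma$ on $\mathfrak g_{\mathbb Q}$ preserves a $\mathbb Z$-lattice. As a $\Gamma$-module, $\mathfrak g_{\mathbb Q}\otimes\mathbb R=\mathfrak g\oplus\mathfrak c$, where $\mathfrak c=\ker dp$ has an invariant inner product.

**(A2)** Every arithmetic lattice lies in a congruence lattice. Indeed, $\Gamma$ normalizes $p(\mathbf G(\mathbb Q)\cap U)$, where $U$ is the closure of $\mathbf G(\mathbb Q)\cap p^{-1}(\Gamma)$ in $\mathbf G(\mathbb A_f)$.

**(A3)** A lattice in $G$ lies in only finitely many lattices.

### Quoted theorems

**(T1) Arithmetic Margulis lemma** ([FHR, Theorem 3.1], based on Breuillard's height gap theorem). There is $\varepsilon=\varepsilon(X)>0$ with the following property. If $\Gamma$ is arithmetic with trace field $F$, and $x\in X$, then the elements of $\Gamma$ with $d_\gamma(x)\le\varepsilon[F:\mathbb Q]$ generate a virtually nilpotent group. Note that $\dim\mathbf G\le[F:\mathbb Q]\dim G$.

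**(T2) Strong approximation** ([No, Theorem 5.4]; see also [Pi]). Let $\mathbf L$ be a simply connected semisimple $\mathbb Q$-group. A Zariski-dense subgroup of an arithmetic subgroup of $\mathbf L(\mathbb Q)$ has open closure in $\mathbf L(\mathbb A_f)$.

**(T3) Kazhdan–Margulis theorem** [KM]. There is an open neighbourhood $\Omega$ of $1$ in $G$ such that every discrete subgroup has a conjugate meeting $\Omega$ only in $1$.

**(T4) Convex hulls** [Bow, §2.5]. The closed convex hull of a $\lambda$-quasiconvex subset $E\subset X$ lies within a distance of $E$ that depends only on $\lambda$ and $X$.

**(T5) Gromov's Cartan–Hadamard theorem** [Co, Theorem A.1]. For each $\delta_0>0$ there are $s_0,\delta_1>0$ such that a simply connected length space is $\delta_1$-hyperbolic whenever all its balls of radius $s_0$ are $\delta_0$-hyperbolic.

**(T6) Free subgroups** [KW, Theorem 2.4]. For each $k$ there is $K(k)$ with the following property. Let a group act isometrically on a proper geodesic $\delta$-hyperbolic space, with $\delta>0$. Then every $k$-tuple either freely generates a free group, or is Nielsen equivalent to a tuple with an entry that moves some point by less than $K(k)\delta$.

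By induction on $k$, it follows that all $k$-generated subgroups are free if every nontrivial element moves every point by at least $\delta\max_{j\le k}K(j)$.

## 3. Bounded subgroups of congruence lattices

If $\Delta<G$ is discrete and non-elementary, then **$\mathfrak g$ is a semisimple $\Delta$-module**. Otherwise the Zariski closure of $\Delta$ would have a nontrivial unipotent radical. That radical has a unique fixed point in $\partial X$, which $\Delta$ would fix.

**Lemma 3.1.** *For each $t$, the non-elementary $t$-bounded subgroups of arithmetic lattices in $G$ form finitely many $G$-conjugacy classes.*

*Proof.* We first count characters, as in [BMR]. Fix $o\in X$ and let $\Phi$ be the free group of rank $\lfloor t\rfloor$. Up to conjugacy, a subgroup as in the statement is the image of a homomorphism $\rho:\Phi\to\Gamma$, where $\Gamma$ is arithmetic and the generators move $o$ by at most $t$.

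The image is not virtually nilpotent, so (T1) bounds $\dim\mathfrak g_{\mathbb Q}$ in terms of $t$. For $w\in\Phi$, the element $\rho(w)$ lies in a compact subset of $G$ depending only on $w$ and $t$. By (A1), its characteristic polynomial on $\mathfrak g_{\mathbb Q}$ has integer coefficients, bounded degree and bounded roots. Hence $\operatorname{tr}(\rho(w)|\mathfrak g)$ has only finitely many possible values.

Apply the Hilbert basis theorem to the equations $\operatorname{tr}\rho(w)=\operatorname{tr}\rho'(w)$. It shows that the character of a representation $\Phi\to GL(\mathfrak g)$ is determined by its values on a fixed finite set of words. So only finitely many characters occur. Our representations are semisimple, and therefore lie in finitely many $GL(\mathfrak g)$-conjugacy classes.

It remains to show that such a class $O$ meets $\operatorname{Hom}(\Phi,G)$ in finitely many $G$-classes. We use Richardson's argument [Ri]. The intersection is semialgebraic, so it is a finite union of connected smooth submanifolds. A smooth path in one of them can be written $\rho_s=a_s\rho_0a_s^{-1}$, with $a_s$ a smooth path in $GL(\mathfrak g)$. For $u_s=\dot a_sa_s^{-1}$ we have
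$$\dot\rho_s(w)\rho_s(w)^{-1}=u_s-\rho_s(w)u_s\rho_s(w)^{-1}.$$
The left side lies in $\operatorname{ad}\mathfrak g$. The trace form is nondegenerate on $\operatorname{ad}\mathfrak g$, so there is a $G$-equivariant projection $\mathfrak{gl}(\mathfrak g)\to\operatorname{ad}\mathfrak g$. The equation remains true when $u_s$ is replaced by its projection $v_s$.

Solve $\dot g_s=v_sg_s$ in $G$, with $g_0=1$. Then $g_s\rho_0g_s^{-1}$ satisfies the same differential equation as $\rho_s$, so the two are equal. Thus each of the finitely many submanifolds lies in a single $G$-class. ∎

**Lemma 3.2.** *Let $\Delta$ be a non-elementary subgroup of an arithmetic lattice, with core $Y$. There is a discrete group $\Lambda<G$ that preserves $Y$, acts on $Y$ with finite covolume, and is contained in every congruence lattice that contains $\Delta$.*

*Proof.* **Construction.** We define $\Lambda$ in terms of $\Delta$ alone. Let $A$ be the $\mathbb Q$-span of $\Delta$ in $\operatorname{End}_{\mathbb R}(\mathfrak g)$. For any arithmetic lattice containing $\Delta$, restriction embeds $A$ in $\operatorname{End}_{\mathbb Q}(\mathfrak g_{\mathbb Q})$, by (A1). So $A$ is a finite-dimensional $\mathbb Q$-algebra.

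Let $\mathbf H$ be the Zariski closure of $\Delta$ in the $\mathbb Q$-group of units of $A$. Each of the embeddings above identifies $\mathbf H$ with the Zariski closure of $\Delta$ in $\operatorname{Aut}(\mathfrak g_{\mathbb Q})$. Since $\mathfrak g\oplus\mathfrak c$ is a semisimple $\Delta$-module, $\mathbf H^\circ$ is reductive. Let
$$f:\mathbf L\to[\mathbf H^\circ,\mathbf H^\circ]$$
be the simply connected cover. Composing $f$ with the action of $A\otimes\mathbb R$ on $\mathfrak g$ gives a homomorphism $q:\mathbf L(\mathbb R)\to GL(\mathfrak g)$.

Put $\tilde\Delta=\mathbf L(\mathbb Q)\cap f^{-1}(\Delta)$ and $\Delta_0=\Delta\cap\mathbf H^\circ$. The commutator map of $\mathbf H^\circ$ lifts to a $\mathbb Q$-morphism $\mathbf H^\circ\times\mathbf H^\circ\to\mathbf L$. Hence $f(\tilde\Delta)\supset[\Delta_0,\Delta_0]$, and $\tilde\Delta$ is Zariski dense in $\mathbf L$. It lies in an arithmetic subgroup, because $f$ has finite kernel and $\Delta$ preserves a lattice in $\mathfrak g_{\mathbb Q}$.

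By (T2), the closure $V$ of $\tilde\Delta$ in $\mathbf L(\mathbb A_f)$ is compact and open. Define
$$\Lambda=q(\mathbf L(\mathbb Q)\cap V).$$

**Containment.** Let $\Gamma\supset\Delta$ be a congruence lattice, with data $(\mathbf G,p,U)$. Since $\mathbf L$ is simply connected, the morphism $\mathbf L\to\operatorname{Aut}(\mathfrak g_{\mathbb Q})^\circ$ lifts to a $\mathbb Q$-morphism $\iota:\mathbf L\to\mathbf G$. On real points $q=p\circ\iota$, since both give the action on $\mathfrak g$.

Given $\lambda\in\mathbf L(\mathbb Q)\cap V$, density gives $\mu\in\tilde\Delta$ with $\iota(\mu^{-1}\lambda)\in U$. Then
$$q(\lambda)=q(\mu)\,p(\iota(\mu^{-1}\lambda))\in\Delta\cdot p(\mathbf G(\mathbb Q)\cap U)\subset\Gamma.$$
So $\Lambda\subset\Gamma$. At least one such $\Gamma$ exists by (A2), so $\Lambda$ is discrete.

**Finite covolume.** The group $L=q(\mathbf L(\mathbb R))$ is a closed connected semisimple subgroup of $G$, normalized by $\Delta$. It is noncompact because it contains $[\Delta_0,\Delta_0]$. By the Borel–Harish-Chandra theorem, $\mathbf L(\mathbb Q)\cap V$ is a lattice in $\mathbf L(\mathbb R)$, so $\Lambda$ is a lattice in $L$. By the Karpelevich–Mostow theorem, some $L$-orbit $Y'$ is a subspace of $X$. It suffices to prove $Y'=Y$.

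The limit set of $L$ is $\partial Y'$. Since $\Delta$ normalizes $L$, it preserves $Y'$, so $Y\subset Y'$.

Conversely, let $\mathfrak s\subset\mathfrak g$ be the Lie algebra of the stabilizer of $Y$. The identity component of this stabilizer is transitive on $Y$ and has limit set $\partial Y$. So any element of $G$ that preserves $\mathfrak s$ preserves $Y$. Now $\Delta$ preserves $\mathfrak s$, hence so does $A\otimes\mathbb R$, and hence so does $L$. Thus $L$ preserves $Y$, which gives $\partial Y'\subset\partial Y$ and $Y'\subset Y$. ∎

The next proposition contains all the arithmetic needed for Theorem A.

**Proposition 3.3.**

(a) *For each $t$, only finitely many conjugacy classes of congruence lattices contain a $t$-bounded subgroup with core $X$.*

(b) *There is a nondecreasing function $\varphi(t)\ge t$, defined for $t\ge1$ and depending only on $X$, with the following property. Let $\Gamma$ be a congruence lattice, let $Y$ be the core of a $t$-bounded subgroup of $\Gamma$, and let $y\in Y\setminus T_1(\Gamma)$. Then $Y$ is the core of a subgroup of $\Gamma$ that is $\varphi(t)$-bounded at $y$.*

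*Proof.* Let $\Delta_1,\dots,\Delta_N$ represent the classes in Lemma 3.1. Let $Y_i$ be their cores and $\Lambda_i$ the groups from Lemma 3.2.

In (a), a conjugate of the given lattice contains some $\Lambda_i$ with $Y_i=X$. This $\Lambda_i$ is a lattice in $G$, so (A3) applies.

For (b), suppose first that $\dim Y\ge2$. After conjugating, $Y=Y_i$ and $\Gamma$ contains both $\Delta_i$ and $\Lambda_i$. Each point of $Y_i\setminus T_1(\Lambda_i)$ is the centre of a ball of radius $1/2$ that embeds in the finite-volume space $\Lambda_i\backslash Y_i$. Therefore
$$Y_i\setminus T_1(\Lambda_i)\subset\Lambda_iK_i$$
for a compact set $K_i$ independent of $\Gamma$. Choose $\lambda\in\Lambda_i$ with $y\in\lambda K_i$. The subgroup $\lambda\Delta_i\lambda^{-1}$ of $\Gamma$ has core $Y$. It is $t'$-bounded at $y$, where $t'$ depends only on $\Delta_i$ and $K_i$.

Suppose now that $Y$ is a line. The generators preserve $Y$ and move the projection of their base point to $Y$ by at most $t$. They have no common fixed point on $Y$. So some generator, or some product of two generators, translates $Y$ by a nonzero amount at most $2t$. The cyclic group it generates has core $Y$ and is $2t$-bounded at every point of $Y$.

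Take $\varphi(t)$ to be at least $2t$ and at least each of the finitely many $t'$. ∎

## 4. Enclosing the thin part in convex sets

**Definition.** A *$\sigma$-family* for a lattice $\Gamma$ is a $\Gamma$-invariant collection $\mathcal C$ of subsets of $X$, possibly empty, such that:

1. each member is the closed $1$-neighbourhood of a nonempty closed convex set;
2. distinct members are at distance at least $\sigma$;
3. $T_\sigma(\Gamma)$ lies in the union of the interiors of the members;
4. no member equals $X$.

**Proposition 4.1.** *For each $\sigma\ge1$, all but finitely many conjugacy classes of congruence lattices have a $\sigma$-family.*

We first prove two geometric lemmas.

**Lemma 4.2.** *For each $s$ there is $t$ such that every discrete $\Gamma<G$ with $T_s(\Gamma)=X$ contains a $t$-bounded subgroup with core $X$.*

*Proof.* Suppose that, for each $i$, the group $\Gamma_i$ has $T_s(\Gamma_i)=X$ and no $i$-bounded subgroup with core $X$. By (T3) we may assume $\Gamma_i\cap\Omega=\{1\}$. Pass to a subsequence converging in the Chabauty topology to $\Gamma_\infty$. Then $\Gamma_\infty\cap\Omega=\{1\}$, so $\Gamma_\infty$ is discrete. Also $T_s(\Gamma_\infty)=X$, because $\{g\notin\Omega:d_g(x)\le s\}$ is compact for each $x$.

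We claim that the limit set of $\Gamma_\infty$ is $\partial X$. If not, its domain of discontinuity in $\partial X$ contains a point with trivial stabilizer, since each nontrivial isometry has nowhere dense fixed set in $\partial X$. That point has a neighbourhood in $X\cup\partial X$ disjoint from all its nontrivial translates. The neighbourhood contains arbitrarily large balls of $X$, contradicting $T_s(\Gamma_\infty)=X$.

Loxodromic fixed points of $\Gamma_\infty$ are therefore dense in $\partial X$, and some finite tuple in $\Gamma_\infty$ generates a group with core $X$. This tuple has no common fixed point in $\partial X$ and no common invariant proper subspace. That is an open condition on tuples, since every sequence of proper subspaces has a subsequence converging to a proper subspace or to a point of $\partial X$.

Approximating tuples in $\Gamma_i$ thus generate groups with core $X$ for large $i$. These groups are $t$-bounded for a fixed $t$, a contradiction. ∎

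The *$R$-components* of $Z\subset X$ are the classes of the equivalence relation on $Z$ generated by $d(x,x')\le R$.

**Lemma 4.3.** *There are constants $R_1\ge10$ and $c$, depending only on $X$, with the following property. Let $R\ge R_1$, and suppose that $Z\subset X$ satisfies*
$$x,x'\in Z,\ d(x,x')\le R\ \Longrightarrow\ \text{each point of }[x,x']\text{ is within }2\text{ of a point of }Z.\tag{$*$}$$
*Then the closed convex hull of each $R$-component $E$ of $Z$ lies within distance $c$ of $E$.*

*Proof.* By $(*)$, two points of $Z$ at distance $D\le R$ are joined by a chain in $Z$ with at most $D/6+1$ steps, each of length at most $10$.

Given two points of $E$, choose a chain $x_0,\dots,x_N$ in $Z$ between them, with steps of length at most $10$ and $N$ minimal. It lies in $E$. Minimality gives
$$6|i-j|-6\le d(x_i,x_j)\le10|i-j|\qquad\text{whenever }|i-j|\le R/10.$$
So the chain is a local quasigeodesic with fixed constants. For $R$ large, the local-to-global principle and the Morse lemma [CDP, Chapter 3] show that $[x_0,x_N]$ lies within a distance $\lambda$ of the chain, with $\lambda$ independent of $R$. Thus $E$ is $\lambda$-quasiconvex, and (T4) applies. ∎

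*Proof of Proposition 4.1.* Define constants, independent of the lattice, by
$$R=\max\{R_1,\sigma+2c+2\},\qquad t_0=2R+1,\qquad t_{j+1}=2\varphi(t_j)+2R.$$
Let $\Gamma$ be a congruence lattice. For $1\le j\le n$, let $\mathcal Y_j$ be the set of $j$-dimensional subspaces that are cores of $t_j$-bounded subgroups of $\Gamma$. Put
$$Z=T_{t_0}\ \cup\ \bigcup_{j=1}^n\ \bigcup_{Y\in\mathcal Y_j}Y.$$
This set is $\Gamma$-invariant, and $Z\subset T_{\varphi(t_n)}$ by Proposition 3.3(b).

**The set $Z$ satisfies $(*)$.** Let $x,x'\in Z$ with $d(x,x')\le R$. If either point lies in $T_1$, then $[x,x']\subset T_{2R+1}\subset Z$. So assume that neither does.

Assign to $x$ a level $j$ and a finite set $S\subset\Gamma$ as follows.

* If $x\in T_{t_0}$, let $j=0$ and $S=\{\gamma\}$, where $\gamma\ne1$ and $d_\gamma(x)\le t_0$.
* Otherwise choose $j\geq 1$ and $Y\in\mathcal Y_j$ containing $x$. Let $S$ be the generating set given by Proposition 3.3(b), so that $\langle S\rangle$ has core $Y$.

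In both cases $S$ has at most $\varphi(t_j)$ elements, each moving $x$ by at most $\varphi(t_j)$. Define $j'$ and $S'$ for $x'$ in the same way, and assume $j\ge j'$. Then $\Delta=\langle S\cup S'\rangle$ is $t_{j+1}$-bounded at $x$.

Suppose that $\Delta$ has no core. Then $j=j'=0$, and $\Delta$ fixes a point $z\in X\cup\partial X$. Displacements do not increase towards $z$, so the geodesics from $x$ and $x'$ to $z$ lie in $T_{t_0}$. The segment $[x,x']$ lies within $1$ of their union.

Suppose that $\Delta$ has a core $W$, of dimension $i$. If $j>0$, then $W\supset Y$. So either $j>0$ and $W=Y$, or else $i\ge j+1$. In the second case $\Delta$ is $t_i$-bounded. In both cases $W\in\mathcal Y_i$, and hence $W\subset Z$.

Let $w,w'$ be the nearest points of $W$ to $x,x'$. If $j>0$, then $w=x$. If $j=0$, then $\gamma$ preserves $W$, so $d_\gamma(w)\le d_\gamma(x)$, and convexity gives $[x,w]\subset T_{t_0}$. The same reasoning applies to $x'$. Thus
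$$[x,w]\cup[w,w']\cup[w',x']\subset Z.$$
The segment $[x,x']$ lies within $2$ of this path. This proves $(*)$.

**The family.** For each $R$-component $E$ of $Z$, let $C_E$ be the closed $1$-neighbourhood of its closed convex hull. By Lemma 4.3, $C_E$ lies within $c+1$ of $E$. So the sets belonging to distinct components are at distance at least $R-2c-2\ge\sigma$. Their interiors cover $Z\supset T_\sigma$.

These sets therefore form a $\sigma$-family unless one of them is $X$. In that case $T_s(\Gamma)=X$ for $s=\varphi(t_n)+2c+4$. By Lemma 4.2 and Proposition 3.3(a), this happens for only finitely many conjugacy classes of $\Gamma$. ∎

## 5. Collapsing the convex sets

**Proposition 5.1.** *For each $k$ there is $\sigma_0=\sigma_0(X,k)$ with the following property. If a lattice $\Gamma<G$ has a $\sigma$-family $\mathcal C$ with $\sigma\ge\sigma_0$, then $\Gamma$ has a quotient $\bar\Gamma$ that satisfies (2) and (3) of Theorem A and kills the stabilizer of every member of $\mathcal C$.*

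*Proof.* Put $s=\sigma/100$. Below, "$s$ large" means large in terms of $X$ and $k$ only. All balls are open.

**Step 1: the collapsed space.** Let $X_0$ be the complement in $X$ of the interiors of the members of $\mathcal C$. The distance to a closed convex set is $C^1$ with unit gradient outside that set. So $X_0$ is an $n$-manifold with $C^1$ boundary. It is nonempty by conditions (2) and (4) for a $\sigma$-family.

Nontrivial elements of $\Gamma$ move each point of $X_0$ by more than $\sigma$. Since $\Gamma$ has finite covolume, $M=\Gamma\backslash X_0$ is a compact manifold with boundary, possibly disconnected. It follows that $\mathcal C$ has finitely many $\Gamma$-orbits.

Let $Q$ be obtained from $\Gamma\backslash X$ by collapsing the image of each $C\in\mathcal C$ to a point $v_C$, one point for each orbit. Equivalently, $Q$ is obtained from $M$ by coning off finitely many unions of components that partition $\partial M$. Thus $Q$ is a connected finite polyhedron of dimension $n$. Since $n\ge2$,
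$$H_n(Q;\mathbb Z/2)\cong H_n(M,\partial M;\mathbb Z/2)\ne0.\tag{1}$$

**Step 2: the quotient map.** Let $\tilde Q$ be the universal cover of $Q$, and $\bar\Gamma$ its deck group. The map $X\to Q$ lifts to a map $X\to\tilde Q$, equivariant for a homomorphism $\psi:\Gamma\to\bar\Gamma$. Each $C\in\mathcal C$ is connected, so it maps to a single point of $\tilde Q$. Deck transformations act freely, so $\psi$ kills the stabilizer of $C$.

The induced map $X\to\psi(\Gamma)\backslash\tilde Q$ factors through $Q$. This gives a section of the connected covering $\psi(\Gamma)\backslash\tilde Q\to Q$. The covering is therefore trivial, and $\psi$ is onto.

**Step 3: the metric.** For $y,z\in X$, let $d_Q(y,z)$ be the infimum, over all paths from $y$ to a point of $\Gamma z$, of the length of the part of the path outside $\bigcup\mathcal C$. This pseudometric descends to $Q$. We describe two kinds of *model balls*.

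(i) *If $a\le s$ and $d(x,\bigcup\mathcal C)>3a$, then the ball of radius $a$ about $x$ in $Q$ is isometric to $B_X(x,a)$.*

Indeed, a path of outside length less than $2a$ starting in $B_X(x,a)$ never reaches $\bigcup\mathcal C$. If it ends in $\gamma B_X(x,a)$, then $d_\gamma(x)<4a$, so $\gamma=1$.

(ii) *Let $C\in\mathcal C$ have stabilizer $H$, and put $\tau=d(\cdot,C)$. For $a\le4s$, the ball of radius $a$ about $v_C$ is the image of $\{\tau<a\}$, and for $y,z\in\{\tau<a\}$,*
$$d_Q(y,z)=\inf_{h\in H}\min\{d(y,hz),\ \tau(y)+\tau(z)\}.\tag{2}$$

Indeed, a path from $y$ of outside length less than $8s$ stays within $12s$ of $C$, and so meets no other member. If it ends at $\gamma z$, then $d(C,\gamma C)<16s$, so $\gamma\in H$. The two terms in (2) correspond to paths that miss $C$ and paths that meet $C$.

These descriptions show that $d_Q$ is a length metric inducing the topology of $Q$. Model balls are contractible; in case (ii), slide each point along the geodesic to its nearest point of $C$. Every ball of radius $a\le s$ lies in a model ball of radius at most $4a$.

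**Step 4: model balls are uniformly hyperbolic.** Let $X$ be $\delta$-hyperbolic. Only case (ii) needs an argument.

Let $\pi$ be the nearest-point projection to $C$. The projection lemma in hyperbolic spaces [CDP, Chapter 10, §2] gives a constant $c_0$, independent of $C$, such that
$$d(\pi y,\pi z)>c_0\ \Longrightarrow\ d(y,z)\ge\tau(y)+\tau(z).$$
Put
$$\langle y,z\rangle=\max\{0,\tfrac12(\tau(y)+\tau(z)-d(y,z))\}.$$
If $\langle x,y\rangle$ and $\langle y,z\rangle$ are positive, then $w=\pi y$ is within $c_0$ of both $\pi x$ and $\pi z$. Hence
$$\begin{aligned}\langle x,z\rangle&\ge(x|z)_w-c_0\\&\ge\min\{(x|y)_w,(y|z)_w\}-\delta-c_0\\&\ge\min\{\langle x,y\rangle,\langle y,z\rangle\}-\delta-c_0.\end{aligned}$$
The resulting inequality is trivial if $\langle x,y\rangle$ or $\langle y,z\rangle$ is zero.

By (2), the Gromov product in $Q$ based at $v_C$ is $\sup_{h\in H}\langle y,hz\rangle$. Apply the inequality to $x,hy,hh'z$ and take suprema over $h,h'\in H$. This gives the hyperbolicity inequality at the base point $v_C$, with constant $\delta+c_0$. So every model ball is $\delta_0$-hyperbolic, where $\delta_0=2(\delta+c_0)$ depends only on $X$.

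**Step 5: hyperbolicity and freeness.** Give $\tilde Q$ the lifted length metric. It is a proper geodesic space on which $\bar\Gamma$ acts cocompactly.

A loop in $Q$ of length less than $2s$ lies in a ball of radius $s$, so it is null-homotopic. Hence every nontrivial element of $\bar\Gamma$ moves every point of $\tilde Q$ by at least $2s$. It follows that balls of radius at most $s/2$ in $\tilde Q$ map isometrically onto balls in $Q$.

For $s$ large, Step 4 and (T5) show that $\tilde Q$ is $\delta_1$-hyperbolic, with $\delta_1$ depending only on $X$. Thus $\bar\Gamma$ is word-hyperbolic. For $s$ large, (T6) shows that its $k$-generated subgroups are free.

**Step 6: $\tilde Q$ is contractible.** By Steps 3 and 5, if $0<b<s/10$, then every subset of $\tilde Q$ of diameter at most $b$ lies in a contractible set of diameter at most $10b$.

Let $P$ be the Rips complex whose simplices are the finite subsets of $\tilde Q$ of diameter at most $b_0$. It is contractible for a suitable $b_0=b_0(\delta_1)>0$ [BH, III.Γ.3.23].

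Let $f:S^j\to\tilde Q$ be continuous, with $1\le j\le n$. Triangulate $S^j$ so finely that each simplex has image of diameter at most $b_0$. The values of $f$ on the vertices define a simplicial map to $P$. By relative simplicial approximation, this map extends to a simplicial map on a triangulation of the disc $D^{j+1}$ extending that of $S^j$. We have now defined $f$ on all vertices of the disc, and adjacent vertices have images at distance at most $b_0$.

Extend $f$ over the remaining simplices in order of dimension, using the contractible sets above. Inductively, each $i$-simplex has image of diameter at most $20^ib_0$. The extension is possible provided $s>20^{n+1}b_0$.

So $\tilde Q$ is $n$-connected. It has dimension $n$, so it is contractible. Therefore $Q$ is a finite $n$-dimensional classifying space for $\bar\Gamma$. In particular $\bar\Gamma$ is torsion-free, and by (1) its cohomological dimension is exactly $n$. ∎

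## 6. Proofs of the main results

*Proof of Theorem A.* Choose $\sigma>\max\{\sigma_0,\ell_0,1\}$. By Proposition 4.1, all but finitely many conjugacy classes of congruence lattices have a $\sigma$-family $\mathcal C$. Take the quotient given by Proposition 5.1. It satisfies (2) and (3).

Let $\gamma\ne1$ have $\ell(\gamma)\le\ell_0$. The set $\{d_\gamma\le\sigma\}$ is nonempty, connected, $\gamma$-invariant and contained in $T_\sigma$. So it lies in a single member $C\in\mathcal C$. Then $\gamma C$ meets $C$, so $\gamma C=C$, and $\gamma$ maps to $1$. ∎

*Proof of Theorem B.* Suppose that $\Gamma$ has a quotient $\bar\Gamma$ as in Theorem A and contains a $(k,\ell_0)$-generated lattice $\Gamma'$. The image of $\Gamma'$ in $\bar\Gamma$ is generated by $k$ elements, so it is free. It also has finite index, so its cohomological dimension is $n\ge2$. This is a contradiction. Hence only the finitely many exceptional classes can contain such a $\Gamma'$. The last assertion follows from (A2). ∎

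*Proof of Corollary C.* Let $\mathcal R\subset G$ be a conjugation-invariant set of elements of finite order. Let $\Gamma'$ be an arithmetic lattice that is maximal among lattices generated by elements of $\mathcal R$. By (A2) it lies in a congruence lattice $\Gamma$. Maximality gives $\Gamma'=\langle\Gamma\cap\mathcal R\rangle$, so $\Gamma$ determines $\Gamma'$. By Theorem B there are finitely many possibilities for $\Gamma$ up to conjugacy in $G$. The same then holds up to conjugacy in the finite-index subgroup $G^\circ$. ∎

*Proof of Corollary D.* Suppose that $\Gamma\backslash\mathbb H^3$ is a link complement in a closed manifold $W$. The kernel of the surjection $\Gamma\to\pi_1(W)$ is generated by conjugates of meridians, and these are parabolic. If $\pi_1(W)$ has $k$ generators, then $\Gamma$ is $(k,0)$-generated, and Theorem B applies.

By Armstrong's theorem [Ar], the underlying space of $\Gamma\backslash X$ is simply connected exactly when $\Gamma$ is generated by elements with fixed points. Again Theorem B applies. ∎

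*Proof of Corollary E.* Suppose that $\Gamma$ has a quotient $\bar\Gamma$ as in Theorem A, with $\ell_0=0$. Choose a nonempty smooth Zariski-open set $V\subset\Gamma\backslash\mathbb B^m$ over which $\mathbb B^m\to\Gamma\backslash\mathbb B^m$ is unramified. Its preimage is connected, so the monodromy $\pi_1(V)\to\Gamma$ is onto.

Let $\bar V$ be a smooth projective compactification of $V$. The kernel of the surjection $\pi_1(V)\to\pi_1(\bar V)$ is normally generated by loops in holomorphic punctured discs. By the Schwarz lemma, each such loop is freely homotopic to arbitrarily short loops, so its monodromy has translation length zero. Therefore the surjection $\pi_1(V)\to\bar\Gamma$ factors through $\pi_1(\bar V)$. Finally, the fundamental group is a birational invariant of smooth projective varieties. ∎
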